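\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sine}{\mathsf S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

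\title[Sums of independent random matrices]
{Large $n$ limit of sums of independent random matrices:
universality from entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ and $Y$ be independent random Hermitian matrices of size
$n\times n$ whose laws have relative entropy $O(n^2)$ with respect to the
Gaussian unitary ensemble. Under this assumption alone we prove that the
eigenvalue spacings of $X+Y$ are governed by the sine kernel as
$n\to\infty$. The entries of each matrix may depend on each other in any
way, the densities may be discontinuous, and no invariance is required.
The statement is averaged over the label of the eigenvalue, which is
necessary in this generality. As a consequence, every ensemble with such an
entropy bound has universal spacings after the addition of an external
source, for all sources outside a set whose Gaussian measure is smaller
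than $e^{-Cn^2}$ for every $C$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper is about the local eigenvalue statistics of a sum
\begin{equation}\label{model}
H=X+Y
\end{equation}
of two independent random Hermitian matrices of size $n\times n$, as
$n\to\infty$. The basic example is the ensemble with external source,
\begin{equation}\label{source}
\frac1{Z_n}\,e^{-n\Tr(\mathsf V(M)-AM)}dM,
\end{equation}
for $\mathsf V(M)=\frac12M^2$. It is the law of $A+G$, where $G$ has the law
$\gamma_n\propto e^{-\frac n2\Tr M^2}dM$ of the Gaussian unitary ensemble
(GUE). Bleher and Kuijlaars \cite{BK} obtained the sine and Airy kernels for
a source with two eigenvalues, by a Riemann-Hilbert method that was meant to
reach beyond the Gaussian case. The problem behind their work is Dyson's
universality conjecture: the sine kernel should appear regardless of the
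details of the ensemble.

The conjecture has since been proved for many ensembles. Among them are
unitarily invariant ensembles \cite{BI,DKMVZ}, Wigner matrices
\cite{EPRSY,TV}, the model \eqref{source} with an even polynomial potential
and a symmetric two-point source \cite{BDK}, weakly coupled several-matrix
models \cite{FG}, and matrices with decaying correlations \cite{EKS}. The
characterization of the sine process by loop equations \cite{BoH} has
recently added polynomials in Wigner matrices \cite{GHW}. For the sum
\eqref{model}, universality is known when one summand is Gaussian
\cite{BH,Jo,Sh,LSY,CNV} or a Wigner matrix \cite{LSSY}, and, in the work of
Che and Landon \cite{CL}, when the eigenvectors are Haar distributed. Each
of these results uses a specific description of the law of the matrix. We
show that for a sum of two independent matrices no such description is
needed.

We call a sequence of random matrices $X=X_n$ \emph{admissible} if its
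relative entropy with respect to the GUE satisfies
\begin{equation}\label{adm}
D(X_n\,\|\,\gamma_n)=O(n^2).
\end{equation}
This is a bounded amount of entropy per matrix entry. It holds if the
entries of $\sqrt n\,X$ have bounded second moments and a joint density at
most $C^{n^2}$. It holds for the GUE conditioned on an arbitrary event of
probability at least $e^{-Cn^2}$. It holds for \eqref{source} if
$\Tr A^2=O(n)$ and $\mathsf V$ is measurable and locally bounded with
$\mathsf V(x)\ge cx^2-C$. It is preserved by adding a source $A$ with
$\Tr A^2=O(n)$. In particular $A+G$ is the sum of two independent admissible
matrices.

Let $\la_1<\dots<\la_n$ be the eigenvalues of $H$, and let
\[
g_i=n(\la_{i+1}-\la_i),\qquad 1\le i\le n-1,
\]
be the rescaled gaps. We put $g_i=1$ for other $i$. Let $\iota$ be uniform
on $\{1,\dots,n-1\}$ and independent of $H$. We denote by $\mu(H)$ the law
of $(g_{\iota+j})_{j\in\Z}$ on $(0,\infty)^\Z$. Let $\Sine_\rho$ be the law
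of the sequence of gaps, seen from a typical point (the Palm measure), of
the determinantal process with kernel
\begin{equation}\label{sine}
\frac{\sin\pi\rho(x-y)}{\pi(x-y)}.
\end{equation}
It is shift invariant and ergodic, with mean gap $1/\rho$, see \cite{So}.
Our main result is the following.

\begin{theo}\label{main1}
Let $X$ and $Y$ be independent and admissible. Then the sequence $\mu(X+Y)$
is tight, and each of its limit points has the form
\begin{equation}\label{mixture}
\int_0^\infty\Sine_\rho\,\varpi(d\rho)
\end{equation}
for a probability measure $\varpi$ on $(0,\infty)$.
\end{theo}

The parameter $\rho$ is the density of eigenvalues near $\la_\iota$. It
drops out of every statistic that does not depend on the unit of length. For
a function $f$ on $(0,\infty)^m$ we write
\[
\langle f\rangle_H=\frac1n\sum_{i=1}^{n-m}f(g_i,\dots,g_{i+m-1}),
\]
and we call $f$ scale invariant if $f(cg)=f(g)$ for all $c>0$.

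\begin{theo}\label{main2}
Let $X$ and $Y$ be independent and admissible. For every bounded continuous
scale invariant $f$,
\begin{equation}\label{lln}
\lim_{n\to\infty}\E\left|\langle f\rangle_{X+Y}-\Sine_1(f)\right|=0.
\end{equation}
In particular, the empirical distribution of the unfolded spacings
\begin{equation}\label{unfold}
\frac{k(\la_{i+1}-\la_i)}{\la_{i+k}-\la_i},\qquad 1\le i\le n-k,
\end{equation}
converges in probability to the Gaudin-Mehta distribution, the law of $g_0$
under $\Sine_1$, as first $n\to\infty$ and then $k\to\infty$.
\end{theo}

\begin{rem}
Take any two measurable sets of Hermitian matrices, each of GUE measure at
least $e^{-Cn^2}$. The theorem says that almost all sums of an element of
the first set and an element of the second have GUE spacings. The sets may
be chosen together, with the purpose of defeating this conclusion.
\end{rem}

Our last result returns to a deterministic source. It says that an arbitrary
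admissible ensemble becomes universal under almost any source.

\begin{theo}\label{main3}
Let $X$ be admissible, let $f$ be as in Theorem {\rm\ref{main2}}, and let
$\ep>0$. Then
\[
\lim_{n\to\infty}\frac1{n^2}\log\gamma_n
\left\{A:\ \E\left|\langle f\rangle_{X+A}-\Sine_1(f)\right|>\ep\right\}
=-\infty.
\]
\end{theo}

\begin{rem}
The examples of Section \ref{sec:ex} show that the form of these statements
is close to optimal. A single admissible matrix need not be universal, nor
need the sum of two dependent ones. The bound $O(n^2)$ in \eqref{adm} cannot
be replaced by $\ep n^2\log n$. Universality can fail at a prescribed label
in the middle of the spectrum, so the average over labels is needed. We do
not treat the edges of the spectrum or real symmetric matrices, and we do
not identify $\rho$ with a global density of states.
\end{rem}

The usual proofs of universality begin with a local law. No self-consistent
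equation is available under \eqref{adm}, and we proceed differently. In
Section \ref{sec:gaps} we show by Fourier analysis that most gaps of $X+Y$
are of order $1/n$. Then we make two transformations, which together change
$H$ by a very small amount. The first one, in Section \ref{sec:first}, adds
a Gaussian matrix $W$ to $Y$ and blurs the eigenvectors of the resulting
sum. The entropy bound gives a pair of scales at which both $Y$ and the
eigenvectors look uniformly distributed. The second one, in Section
\ref{sec:second}, subtracts $W$ again in the blurred basis and adds a little
Gaussian noise. We prove that further Gaussian noise cannot enlarge the gaps
of the matrix so obtained. This is the central step. In Section
\ref{sec:model} we solve a model problem, the Gaussian ensemble with a
general source, and find that further noise produces the sine process and
keeps the mean gap. Gaps that do not grow and keep their mean do not change,
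so the sine process was there from the start. The transformations are undone
in Section \ref{sec:undo}, and the theorems are proved in Section
\ref{sec:proofs}.

Several ideas come from other subjects. That two independent weak sources of
randomness do what one cannot is the principle of two-source extractors
\cite{CG}; for conditioned Gaussian vectors see \cite{CR}. Observing a
measure through Gaussian noise is the basis of stochastic localization
\cite{El}, and the selection of a scale by its entropy is as in \cite{Ho}.
Small random rotations serve as a substitute for Dyson Brownian motion in
\cite{CL}.

\section{Entropy and gap sequences}\label{sec:prelim}

All objects depend on $n$, which may run through a subsequence. We put
$d=n^2$. Complex matrices form a real Euclidean space of dimension $2d$ with
inner product $\langle A,B\rangle=\Re\Tr A^*B$ and norm $|A|$. The operator
norm is $\|A\|$. A Ginibre matrix $Z$ has density proportional to
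$e^{-n|Z|^2/2}$. The operator norms of GUE and Ginibre matrices have bounded
moments of all orders, and $\|Z\|\to2\sqrt2$ in probability. For these and
other standard facts on random matrices we refer to \cite{AGZ}.

We write $h$ for differential entropy and $I$ for mutual information. A
random Hermitian matrix $X$ satisfies
\begin{equation}\label{maxent}
h(X)\le\frac d2\log\frac{2\pi e\,\E|X|^2}{d},\qquad
D(X\|\gamma_n)=\frac n2\E|X|^2-h(X)-\frac d2\log\frac n{2\pi}.
\end{equation}
Hence \eqref{adm} is equivalent to
\begin{equation}\label{adm2}
\E|X|^2=O(n),\qquad h(X)=-\frac d2\log n+O(d).
\end{equation}
Adding an independent matrix does not decrease $h$. So admissibility is
preserved when we add an independent matrix $B$ with $\E|B|^2=O(n)$.

Let $\xi$ be a bounded random vector in a Euclidean space and $\zeta$ an
independent standard Gaussian vector. Let $q$ be the density of
$V=\xi+\tau^{-1/2}\zeta$, and put $\cC=\tau\Cov(\xi\,|\,V)$. Direct
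differentiation gives
\begin{equation}\label{tweedie}
\nabla\log q(V)=-\sqrt\tau\,\E[\zeta\,|\,V],\qquad
\nabla^2\log q(V)=\tau(\cC-1),
\end{equation}
and by \cite{GSV,PP},
\begin{equation}\label{immse}
\tau\frac{d}{d\tau}I(\xi;V)=\frac12\E\Tr\cC,\qquad
\tau^2\frac{d^2}{d\tau^2}I(\xi;V)=-\frac12\E\Tr\cC^2 .
\end{equation}
If we differentiate the entropy along the segment from $\xi$ to another
bounded vector $\xi'$ and use the first formula of \eqref{tweedie}, we get
(compare \cite{PW})
\begin{equation}\label{cont}
\left|h(\xi+\tau^{-1/2}\zeta)-h(\xi'+\tau^{-1/2}\zeta)\right|
\le\left(\tau\,\E|\zeta|^2\,\E|\xi-\xi'|^2\right)^{1/2}.
\end{equation}
These formulas also hold conditionally on data that are independent of
$\zeta$. We use Talagrand's transport inequality \cite{Ta} in the following
conditional form. If $W$ is a GUE matrix and $\mathcal D$ is any random
element, then on an extended probability space there is a GUE matrix $W'$,
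independent of $\mathcal D$, with
\begin{equation}\label{tal}
\E|W-W'|^2\le\frac2n\,I(W;\mathcal D).
\end{equation}

We call a sequence $H$ of random Hermitian matrices with simple spectrum
\emph{regular} if
\[
\E|H|^2=O(n)\qquad\text{and}\qquad
\lim_{c\to0}\limsup_{n\to\infty}\P(g_\iota<c)=0.
\]

\begin{lem}\label{reg}
Let $H$ be regular.
\begin{enumerate}
\item[(a)] The sequence $\mu(H)$ is tight. Each limit point is shift
invariant, and under it
$\bar g=\lim_{k\to\infty}\frac1k(g_1+\dots+g_k)$ lies in $(0,\infty)$ almost
surely.
\item[(b)] The random variables
$\Gamma=\max_{j\ne\iota}\dfrac{|j-\iota|}{n|\la_j-\la_\iota|}$ are tight.
\item[(c)] If $w_n\to0$, the largest number of eigenvalues in an interval of
length $w_n$ is $o(n)$ in probability.
\end{enumerate}
\end{lem}

\begin{proof}
At most $|H|^2/b^2$ eigenvalues lie outside $[-b,b]$. So for every $k$ the
number of labels $i\le n-k$ with $g_i+\dots+g_{i+k-1}>b^2k$ is at most
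$|H|^2/b^2+2n/b$. Thus the averages of $k$ consecutive gaps are tight,
uniformly in $k$. With the ergodic theorem this gives (a).

Let $\mathcal B=\{i:g_i<c\}$. By the maximal inequality, the intervals of
labels in which $\mathcal B$ has density above $\frac12$ cover at most
$4\,\#\mathcal B$ labels. If neither $\iota$ nor $\iota-1$ is covered, then
$\Gamma\le2/c$. This gives (b). The number in (c) is at most
$1+\#\mathcal B+nw_n/c$.
\end{proof}

The next lemma says that a small perturbation rotates the eigenvectors in
one of relatively few ways. Counting arguments of this kind go back to
Voiculescu \cite{Vo}.

\begin{lem}\label{net}
Let $H$ be regular and $\La=\diag(\la_1,\dots,\la_n)$. Let $M=O\La'O^*$ be
random, with $O$ unitary and $\La'$ diagonal and increasing, and suppose that
$\E|M-\La|^2=o(n)$. Then there is a random matrix $\hat O$, with values in a
deterministic set of $e^{o(d)}$ unitary matrices, such that
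$\E|O-\hat O|^2=o(n)$.
\end{lem}

\begin{proof}
We have $\La O-O\La=(\La-M)O+O(\La'-\La)$. By the Hoffman-Wielandt
inequality this has norm at most $2|M-\La|$. Hence
\[
\sum_{|\la_a-\la_b|>w}|O_{ab}|^2\le\frac{4|M-\La|^2}{w^2}.
\]
Let $w\to0$ slowly and use Lemma \ref{reg}(c). We find $\delta\to0$,
$\delta\ge1/n$, such that with probability tending to one $O$ is within
$\delta\sqrt n$ of a matrix supported on $|a-b|\le\delta n$. These band
matrices form a space of dimension at most $6\delta d$. So the unitary
matrices within $\delta\sqrt n$ of that space have a $C\delta\sqrt n$-net of
size $(C/\delta)^{6\delta d}=e^{o(d)}$. Let $\hat O$ be a point of the net
nearest to $O$. Since $|O-\hat O|^2\le4n$, the lemma follows.
\end{proof}

\section{Small gaps}\label{sec:gaps}

\begin{prop}\label{wegner}
If $X$ and $Y$ are independent and admissible, then $X+Y$ is regular.
\end{prop}

The proof shows that the joint density of the eigenvalues behaves like an
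entire function of exponential type $O(n)$ in most directions. It vanishes
when two eigenvalues coincide, so by Bernstein's inequality it is small
nearby.

\begin{proof}
Fix $0<\delta<\frac12$. We will find $c>0$ such that, for large $n$, the
probability that $\delta n$ or more gaps are below $c$ is at most $3\delta$.

\emph{Step 1: Fourier representation.} Let $p_X$ be the density of $X$. By
\eqref{adm}, \eqref{adm2} and Markov's inequality, we have
$p_X(X)\le(Cn)^{d/2}$ and $|X|^2\le Cn$ with probability at least
$1-\delta$. We condition $X$ on this event, and $Y$ on the analogous one.
The two matrices stay independent, and it suffices to show that the
probability in question now tends to zero. Below, $C$ may depend on $\delta$
but not on the parameters $\Om$ and $c$.

The density $p=p_X*p_Y$ of $H$ is continuous and supported in $|M|^2\le Cn$.
By Plancherel's theorem,
\[
(2\pi)^{-d}\|\hat p\|_{L^1}\le\|p_X\|_{L^2}\|p_Y\|_{L^2}\le(Cn)^{d/2}.
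\]
In this proof $\la\in\R^n$ lists the eigenvalues in a uniformly random
order, and $\Delta$ is the Vandermonde determinant. By Weyl's formula $\la$
has the density
\begin{equation}\label{weyl}
P(\la)=c_n\Delta(\la)^2\int p(U\la U^*)\,dU,\qquad
c_n=\frac{(2\pi)^{n(n-1)/2}}{\prod_{j\le n}j!}=n^{-d/2}e^{O(d)}.
\end{equation}
Fourier inversion gives
\begin{equation}\label{fourier}
P(\la)=\int_{\R^n}\Delta(\la)^2\,\mathsf J(\la,\xi)\,\sigma(d\xi),
\end{equation}
where $\sigma$ is an absolutely continuous complex measure of total
variation at most $e^{Cd}$, and $\mathsf J$ is the
Harish-Chandra-Itzykson-Zuber integral,
\begin{equation}\label{hciz}
\mathsf J(\la,\xi)=\int e^{i\Tr\xi U\la U^*}dU
=\prod_{j<n}j!\;
\frac{\det(e^{i\la_a\xi_b})}{i^{n(n-1)/2}\Delta(\la)\Delta(\xi)}.
\end{equation}

\emph{Step 2: High frequencies.} Put $k=\lfloor\delta n/12\rfloor$ and
$r=4k$, and let $\Om\ge5$. We call $\xi$ \emph{spread} if its $k$-th largest
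and $k$-th smallest coordinates differ by at least $\Om n$. We claim that
then
\begin{equation}\label{spread}
|\Delta(\la)^2\mathsf J(\la,\xi)|
\le e^{Cd}\,\Om^{-k^2}\prod_a(1+|\la_a|)^{2n}.
\end{equation}
Cut the real line at some point, with $n_1$ coordinates of $\xi$ on the left
and $n_2$ on the right. Take the Laplace expansion of the determinant in
\eqref{hciz} along these two groups of columns. Since $|\mathsf J|\le1$ in
every dimension, a minor of size $m$ is bounded by the product of its two
Vandermonde determinants divided by $\prod_{j<m}j!$. Also
$\prod_{j<n}j!\le n^{n_1n_2}\prod_{j<n_1}j!\prod_{j<n_2}j!$. Therefore
\[
|\Delta(\la)^2\mathsf J(\la,\xi)|\le2^n\prod_a(1+|\la_a|)^{2n}
\prod_{\{a,b\}\text{ separated}}\frac n{|\xi_a-\xi_b|}.
\]
Choose the cut uniformly at random between the $k$-th smallest and the
$k$-th largest coordinate. The $k^2$ extreme pairs are separated, and each
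contributes a factor at most $1/\Om$. A pair at distance $nx$ is separated
with probability at most $x$, and $x\log_+(1/x)\le1$. So for some cut the
other pairs contribute at most $e^d$. This proves \eqref{spread}.

Let $\mathsf k_0$ be a fixed Schwartz function whose Fourier transform is
$1$ on $[-2,2]$, and put
$\mathsf k(y)=\Om n\,\mathsf k_0(\Om ny)(\sin y/y)^{4n}$. The last factor is
the Fourier transform of a probability measure on $[-4n,4n]$. So
$\hat{\mathsf k}=1$ on a neighborhood of $[-\Om n,\Om n]$. With an absolute
constant $C_0$,
\begin{equation}\label{kernelk}
\int|\mathsf k'|\le C_0\Om n,\qquad
\int|\mathsf k(y)|(1+|y|)^{4n}dy\le C_0^n.
\end{equation}
For $1\le l\le r$ let $\mathbf d_l=\mathbf e_l-\mathbf e_{r+l}$ and
\[
\mathsf K_lF(\la)=\int F(\la-y\mathbf d_l)\,\mathsf k(y)\,dy.
\]
The operator $1-\mathsf K_l$ annihilates $\Delta(\la)e^{i\langle\la,\xi\rangle}$
if $|\xi_l-\xi_{r+l}|\le\Om n$. If $\xi$ is not spread, this inequality
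fails for fewer than $2k$ values of $l$, and the same is true for every
permutation of $\xi$. Hence, if $\mathcal J\subset\{1,\dots,r\}$ has at least
$2k$ elements, then $\prod_{l\in\mathcal J}(1-\mathsf K_l)$ removes from
\eqref{fourier} all $\xi$ that are not spread. By \eqref{spread} and
\eqref{kernelk},
\begin{equation}\label{high}
\Big|\prod_{l\in\mathcal J}(1-\mathsf K_l)
\prod_{l\notin\mathcal J}\mathsf K_l\,P(\la)\Big|
\le e^{Cd}\,\Om^{-k^2}\prod_a(1+|\la_a|)^{2n},\qquad\#\mathcal J\ge2k.
\end{equation}
On a ball $|\la|^2=O(n)$ the last product is $e^{O(d)}$.

\emph{Step 3: Zeros of $P$.} Let $z_l$ be a point of $\{\la_j:j>2r\}$
nearest to $\la_l$. For $c\le1$ put
\[
\mathcal A_l=\{|\la_l-z_l|\le c/n\},\quad
\mathsf E_lF(\la)=F(\la+(z_l-\la_l)\mathbf d_l),\quad
\mathsf A_l=(1-\mathsf E_l)\mathsf K_l,
\]
and $\mathcal A=\bigcap_l\mathcal A_l$. Use as coordinates
$\la_1,\dots,\la_r$, the sums $\la_l+\la_{r+l}$, and the $\la_j$ with
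$j>2r$. Then an operator with index $l$ acts on the $l$-th coordinate only,
and operators with different indices commute. Write $\mathsf A_lF$ as the
integral of the derivative of $\mathsf K_lF$ from $z_l$ to $\la_l$. On
$\mathcal A_l$, almost every point of the line lies between $z_l$ and
$\la_l$ only for a set of $\la_l$ of length at most $c/n$. So by
\eqref{kernelk},
\begin{equation}\label{bern}
\|\mathsf A_lF\|_{L^1(\mathcal A_l)}\le C_0c\,\Om\,\|F\|_{L^1}.
\end{equation}
Since $P$ vanishes when two coordinates coincide, $\mathsf E_lP=0$ for all
$l$. Therefore $P=\sum_{\mathcal J}P_{\mathcal J}$, where
\[
P_{\mathcal J}=\prod_l(1-\mathsf E_l)\prod_{l\in\mathcal J}(1-\mathsf K_l)
\prod_{l\notin\mathcal J}\mathsf K_l\,P
=\prod_{l\in\mathcal J}(1-\mathsf A_l)\prod_{l\notin\mathcal J}\mathsf A_l\,P .
\]
We integrate over the intersection of $\mathcal A$ with the ball that
supports $P$, which has volume at most $C^n$. For $\#\mathcal J\ge2k$ we use
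the first expression and \eqref{high}, noting that on $\mathcal A$ the
$\mathsf E_l$ move each $\la_a$ by at most $1/n$. For $\#\mathcal J<2k$ we
use the second expression and \eqref{bern}. If $C_0c\,\Om\le1$, we obtain
\[
\int_{\mathcal A}P\le e^{Cd}\,\Om^{-k^2}+4^r(C_0c\,\Om)^{2k}.
\]
We choose first $\Om$ large and then $c$ small, so that this is at most
$4^{-n}$ for large $n$.

Suppose that at least $\delta n\ge3r$ gaps are below $c$. Then there are $r$
disjoint pairs of eigenvalues at distance less than $c/n$. Form a first set
from one member of each pair, and a second set from $r$ eigenvalues outside
the pairs. With probability at least $3^{-n}$ the random order puts these
sets in the positions $1,\dots,r$ and $r+1,\dots,2r$, and then $\mathcal A$
occurs. So the supposition has probability at most $(3/4)^n$.
\end{proof}

\section{First transformation}\label{sec:first}

From now on $X$ and $Y$ are independent and admissible, and $H=X+Y$. Let $W$
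be a GUE matrix and $Z$ a Ginibre matrix, with $X,Y,W,Z$ independent. For
$K\ge0$ we put
\[
s=K/n,\qquad Y_K=Y+\sqrt s\,W,\qquad X+Y_K=U_K\La_KU_K^*,
\]
where $\La_K$ is diagonal and increasing and the unitary matrix $U_K$ is a
measurable function of $X+Y_K$. Let $\hat\La_K$ be $\La_K$ rounded to
multiples of $n^{-2}$. For $s\le1$ its Shannon entropy is $O(n\log n)$, by
the bound on second moments. We blur the eigenvectors by putting
\begin{equation}\label{defV}
V=RU_K,\qquad R=1+\f Z,\qquad\f=e^{-u/2},\quad u\ge0.
\end{equation}
The matrix $ZU_K$ is Ginibre and independent of $(X,Y,W)$. So
\eqref{tweedie}--\eqref{cont} apply with $\tau=n/\f^2$. Define
\[
\cC=\frac n{\f^2}\Cov(U_K\,|\,V,Y_K,\hat\La_K),\qquad
\chi_K(u)=\frac1d\,I(U_K;V\,|\,Y_K,\hat\La_K)-\frac u2 .
\]
Let $\tilde U$ be the unitary factor in the polar decomposition of $V$. Let
$\cP$ be the orthogonal projection onto the tangent space
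$\{S\tilde U:S^*=-S\}$ of the unitary group, which has dimension $d$. For a
Haar distributed $U_K$ and small $\f$ we would have $\cC\approx\cP$. Our aim
is to find scales at which this holds in general.

\begin{lem}\label{chi}
\begin{enumerate}
\item[(a)] $\dfrac1d\,\E\Tr(\cC-\cP)^2\le-2\chi_K''(u)-2\chi_K'(u)+Ce^{-u}$.
\item[(b)] We have $\chi_0'\ge-\frac12$, $\chi_0\le C$ on $[0,1]$, and
$\chi_0\ge-C$ on $[0,\log n]$.
\item[(c)] As $n\to\infty$, $\chi_K(u)-\chi_0(u)\to0$ uniformly for $K$ and
$u$ in bounded sets.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $x=U_K-\tilde U$. The singular values of $V$ are within $\f\|Z\|$ of
$1$, so $\|x\|\le2\f\|Z\|$. Since both matrices are unitary,
\[
(1-\cP)x=\tfrac12(x\tilde U^*+\tilde Ux^*)\tilde U=-\tfrac12xx^*\tilde U.
\]
As $\tilde U$ is a function of $V$, it follows that
\[
\E\Tr(1-\cP)\cC\le\frac n{\f^2}\,\E|(1-\cP)x|^2\le C\f^2d.
\]
By \eqref{immse}, $\E\Tr\cC=d(2\chi_K'+1)$ and
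$\E\Tr\cC^2=d(2\chi_K'+1-2\chi_K'')$. We insert these three formulas in
$\Tr(\cC-\cP)^2=\Tr\cC^2-2\Tr\cC+d+2\Tr(1-\cP)\cC$.

(b) The first two bounds follow from \eqref{immse} and $|U_0|^2=n$. For the
third one take $K=0$. The matrix $V\hat\La_0V^*-Y$ is a function of
$(V,\hat\La_0,Y)$. It differs from $X$ by
$RHR^*-H+V(\hat\La_0-\La_0)V^*$, which has mean square at most $C\f^2n$. By
\eqref{maxent} and \eqref{adm2},
\[
I(X;V,\hat\La_0\,|\,Y)=h(X)-h(X\,|\,V,\hat\La_0,Y)\ge\frac{ud}2-Cd.
\]
The left-hand side is at most $I(U_0;V\,|\,Y,\hat\La_0)+O(n\log n)$.

(c) Let $K$ and $u$ be bounded sequences. By Proposition \ref{wegner} we may
apply Lemma \ref{net} to $M=U_0^*(X+Y_K)U_0$. It gives $\hat O$ of Shannon
entropy $o(d)$ with $\E|U_K-U_0\hat O|^2=o(n)$. Conditioning on a discrete
variable changes $h$ by at most its Shannon entropy. Also, given $Y_K$, the
matrix $U_K$ is independent of $(Y,W)$. Hence
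\begin{align*}
h(U_K+\f Z\,|\,Y_K,\hat\La_K)&=h(U_K+\f Z\,|\,Y,W,\hat O)+o(d),\\
h(U_0+\f Z\,|\,Y,\hat\La_0)&=h(U_0\hat O+\f Z\,|\,Y,W,\hat O)+o(d),
\end{align*}
where the second line uses the unitary invariance of $Z$. The left-hand
sides differ by $d(\chi_K-\chi_0)$, and the right-hand sides differ by
$o(d)$ because of \eqref{cont}.
\end{proof}

\begin{prop}\label{scales}
Let $0<\theta\le1$. There are sequences $K\to\infty$, $\f\to0$ and
$\kappa\to0$, with $K=o(n)$ and $\theta/3\le K\f^2\le\theta$, such that
\begin{equation}\label{good}
\E\Tr(\cC-\cP)^2=o(d),\qquad h(Y_K)-h(Y_{\kappa K})=o(d).
\end{equation}
\end{prop}

\begin{proof}
Let $\psi$ be a smooth probability density supported in $(0,1)$. Let
$a_K(u)\ge0$ be the right-hand side of Lemma \ref{chi}(a) at $u+v$, averaged
with respect to $\psi(v)dv$. Fix $J\ge1$ and let $n$ be large. With
$\tilde\chi(u)=\int\chi_0(u+v)\psi(v)dv$, Lemma \ref{chi}(b) gives
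\[
\int_0^{2J}a_0(u)\,du\le
2\tilde\chi'(0)+2\tilde\chi(0)-2\tilde\chi'(2J)-2\tilde\chi(2J)+C\le C,
\]
with $C$ independent of $J$. The function $K\mapsto h(Y_K)/d$ is increasing,
and by \eqref{maxent} and \eqref{adm2} its total increase over $[0,n]$ is
bounded. So
\[
b(u)=\frac1d\left(h(Y_{\theta e^u})-h(Y_{\theta e^{u-\sqrt J}})\right)\ge0
\]
has integral at most $C\sqrt J$ over $[J,2J]$. Choose $u\in[J,2J]$ with
$a_0(u)+b(u)\le C/\sqrt J$, and put $K=\theta e^u$ and
$\kappa=e^{-\sqrt J}$. Integration by parts and Lemma \ref{chi}(c) give
$a_K(u)=a_0(u)+o(1)$. So for some $v\in(0,1)$ and $\f=e^{-(u+v)/2}$, both
quantities in \eqref{good} are at most $Cd/\sqrt J$. Finally we let
$J\to\infty$ slowly with $n$.
\end{proof}

\section{Second transformation}\label{sec:second}

Fix $\theta$, take $K,\f,\kappa$ from Proposition \ref{scales}, and write
$U=U_K$. Let $N$ be a further independent GUE matrix. For $t>0$ we define
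\begin{equation}\label{defM}
M_t=\hat\La_K-\sqrt s\,V^*WV+\sqrt{t/n}\,N.
\end{equation}
Up to a rounding error of operator norm $n^{-2}$, the matrix $UM_tU^*$
equals
\begin{equation}\label{defHt}
H_t=H+\sqrt s\,(W-R^*WR)+\sqrt{t/n}\,UNU^*.
\end{equation}
Here $UNU^*$ is a GUE matrix independent of $(X,Y,W,Z)$. So $H_t-Y$ is
admissible and independent of $Y$. By Proposition \ref{wegner}, $H_t$ and
$M_t$ are regular, and $\mu(H_t)$ and $\mu(M_t)$ have the same limit points.

Define a quadratic form on anti-Hermitian matrices by
\[
\cE(S)=\langle S\tilde U,(1-\cC)_+S\tilde U\rangle .
\]
It is a function of $(X,Y_K,Z)$, and $0\le\cE(S)\le|S|^2$. Taking the
positive part is a contraction in the Hilbert-Schmidt norm, so \eqref{good}
gives
\begin{equation}\label{trE}
\E\Tr\cE=\E\Tr\cP\left((1-\cC)_+-(1-\cP)\right)
\le\left(d\,\E\Tr(\cC-\cP)^2\right)^{1/2}=o(d).
\end{equation}
Let $\ad_WB=WB-BW$. For a fixed integer $l\ge1$ we use the polynomials
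\[
\om(y)=(1-y^2/16)^l,\qquad\om_1(y)=(\om(y)-1)/y.
\]
Since $\om_1$ is odd, $\om_1(\ad_W)$ maps Hermitian matrices to traceless
anti-Hermitian ones.

Let $p_t$ be the density of $M_t$. Like every Gaussian convolution it
satisfies
\begin{equation}\label{trivial}
\partial_B^2p_t\ge-\frac{n^2}t\,p_t,\qquad B=B^*,\quad|B|=1.
\end{equation}
We improve on this by producing most of the displacement $B$ with a rotation
of $V$.

\begin{lem}\label{hess}
Fix $t$ and $l$. There is a random variable $\epsilon_n\ge0$ with
$\E\epsilon_n\to0$ such that, for all Hermitian $B$ with $|B|=1$,
\begin{equation}\label{hessineq}
\partial_B^2p_t(M)\ge-n^2p_t(M)\,\E[L(B)\,|\,M_t=M],
\end{equation}
where
\[
L(B)=\frac3\theta\,\cE\big(\om_1(\ad_W)(UBU^*)\big)
+\frac1t\big|\om(\ad_W)(UBU^*)\big|^2+\epsilon_n.
\]
\end{lem}

\begin{proof}
Let $V'=V+\sqrt\f\,Z'$ with another independent Ginibre matrix $Z'$. We
condition on $(Y_K,\hat\La_K,W)$. Because $X$ is independent of $(Y,W)$, the
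conditional density $q$ of $V$ does not depend on $W$. So
$\nabla^2\log q=n\f^{-2}(\cC-1)$ by \eqref{tweedie}. The conditional density
of $(V,V',M_t)$ is a constant multiple of $e^{\mathcal L}$, where
\[
\mathcal L=\log q(V)-\frac n{2\f}|V'-V|^2
-\frac{n^2}{2t}\big|M-\hat\La_K+\sqrt s\,V^*WV\big|^2.
\]
Fix $V'$ and put $y=\big(\om_1(\ad_W)(V'BV'^*)\big)V'$. Let $\partial$ be the
derivative in the variables $(V,M)$ in the constant direction
$(y/\sqrt s,B)$. By the translation invariance of $dV$,
\[
\partial_B^2\int e^{\mathcal L}dV
=\int\left(\partial^2\mathcal L+(\partial\mathcal L)^2\right)e^{\mathcal L}dV
\ge\int\partial^2\mathcal L\;e^{\mathcal L}dV.
\]
Differentiation under the integral is allowed, since $q$ is the Gaussian
convolution of a measure with compact support. We integrate over $V'$ and
the conditioning variables. This gives \eqref{hessineq} with $L(B)$ replaced
by
\begin{equation}\label{exactloss}
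-\frac{\partial^2\mathcal L}{n^2}
=\frac{\langle y,(1-\cC)y\rangle+\f|y|^2}{K\f^2}
+\frac1t\big|B+y^*WV+V^*Wy\big|^2+\frac2{\sqrt{tK}}\Tr(Ny^*Wy).
\end{equation}

Let $S=\om_1(\ad_W)(UBU^*)$. The matrices $V$, $V'$ and $\tilde U$ are
within $2\sqrt\f\,(\|Z\|+\|Z'\|)$ of $U$ in operator norm. In
\eqref{exactloss} we bound $1-\cC$ by $(1-\cC)_+$, which has norm at most
one. We then replace $y$ by $S\tilde U$ in the first term, and $(y,V)$ by
$(SU,U)$ in the second, and we drop $\f|y|^2$ and the last term. The total
error is at most $\sqrt\f+K^{-1/2}$ times a fixed polynomial in $\|W\|$,
$\|N\|$, $\|Z\|$, $\|Z'\|$. We take this bound as $\epsilon_n$. Since
$S^*=-S$,
\[
U\left(B+(SU)^*WU+U^*WSU\right)U^*=UBU^*+\ad_WS=\om(\ad_W)(UBU^*),
\]
and the lemma follows.
\end{proof}

Write $M_t=O\diag(\la)O^*$ with $\la$ increasing, where the columns $o_i$ of
$O$ carry independent uniform phases. We will apply Lemma \ref{hess} in the
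directions
\[
B_i=(o_io_{i+1}^*+o_{i+1}o_i^*)/\sqrt2 .
\]
They depend on $W$. The point of the next lemma is that they carry too
little information for this to matter. Let $\varrho$ be the semicircle law
on $[-2,2]$.

\begin{lem}\label{loss}
For fixed $t$ and $l$,
\[
\limsup_{n\to\infty}\frac1n\sum_{i=1}^{n-1}\E L(B_i)
\le\frac2t\iint\om(a-b)^2\varrho(da)\varrho(db).
\]
\end{lem}

\begin{proof}
Since $s\to0$, we have $\E|M_t-\La_0|^2=o(n)$. Let $\hat O$ be given by
Lemma \ref{net}, and let $\mathcal D=(X,Y_K,Z,\hat O)$. Write
$W=\sqrt{1-\kappa}\,W_1+\sqrt\kappa\,W_2$ with independent GUE matrices
$W_1$ and $W_2$ that are independent of $(X,Y,Z)$. By \eqref{good},
\[
I(W_1;\mathcal D)\le I(W_1;Y_K)+o(d)=h(Y_K)-h(Y_{\kappa K})+o(d)=o(d).
\]
By \eqref{tal} and $\kappa\to0$, there is a GUE matrix $W'$ independent of
$\mathcal D$ with $\E|W-W'|^2=o(n)$.

Let $w_i$ be the columns of $U\hat O$, and
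$B_i'=(w_iw_{i+1}^*+w_{i+1}w_i^*)/\sqrt2$. If $F$ is a polynomial, then
$F(\ad_W)(UB_iU^*)$ is a fixed linear combination of the rank one matrices
$(W^aUo_i)(W^bUo_{i+1})^*$ and their adjoints. Moreover
$\sum_i|W^aUo_i-W'^aw_i|^2=|W^aUO-W'^aU\hat O|^2$. Therefore
\begin{multline}\label{replace}
\sum_i\big|F(\ad_W)(UB_iU^*)-F(\ad_{W'})B_i'\big|^2\\
\le C(1+\|W\|+\|W'\|)^C\left(|W-W'|^2+|O-\hat O|^2\right).
\end{multline}
After division by $n$ the right-hand side tends to zero in probability and
is bounded in $L^2$. So its expectation is $o(n)$.

Now we condition on $\mathcal D$. Then $\cE$ and the basis $(w_i)$ are
fixed, and $W'$ is a GUE matrix. Let $\Pi$ be the projection onto the span
of $w_i$ and $w_{i+1}$. By unitary invariance and Wigner's theorem,
$\Pi W'^a\Pi-\Pi\int x^a\varrho(dx)\to0$ in every $L^p$. As
$B_i'=\Pi B_i'\Pi$, we get, uniformly in $i$ and $\mathcal D$,
\begin{equation}\label{corner}
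\Pi\big(F(\ad_{W'})B_i'\big)\Pi-B_i'\iint F(a-b)\varrho(da)\varrho(db)
\to0\quad\text{in }L^2.
\end{equation}
The operator $\ad_{W'}$ is self-adjoint. So the choice $F=\om^2$ shows that
$\E|\om(\ad_{W'})B_i'|^2$ tends to $\iint\om(a-b)^2\varrho(da)\varrho(db)$.

It remains to treat $S_i=\om_1(\ad_{W'})B_i'$. We have $\E|S_i|^2\le C$.
Split $S_i=S_i^{(0)}+S_i^{(1)}+S_i^{(2)}$, where $S_i^{(1)}$ consists of the
two off-diagonal blocks with respect to $\Pi$, and $S_i^{(2)}$ is the
traceless part of the block $(1-\Pi)S_i(1-\Pi)$. Since $\Tr S_i=0$ and
$\om_1$ is odd, \eqref{corner} gives $\E|S_i^{(0)}|^2\to0$.

The laws of the other two parts are invariant under conjugation by the
unitary group of the range of $1-\Pi$. So the eigenspaces of their second
moment operators are invariant subspaces. A nonzero invariant subspace has
dimension at least $2(n-2)$ in the first case, and $(n-2)^2-1$ in the
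second. Hence the two operators are bounded by $C\mathsf P_i/n$ and by
$C/d$, where $\mathsf P_i$ is the projection onto the off-diagonal blocks. A
given entry in the basis $(w_i)$ lies in these blocks for at most four
values of $i$, so $\sum_i\mathsf P_i\le4$. We conclude that
\[
\frac1n\sum_i\E[\cE(S_i)\,|\,\mathcal D]\le o(1)+\frac Cd\Tr\cE .
\]
Together with \eqref{trE} and \eqref{replace} this proves the lemma.
\end{proof}

We call $f$ on $(0,\infty)^m$ an \emph{increasing test function} if it is
smooth and bounded, and each $\partial f/\partial g_a$ is bounded,
nonnegative, and zero for $g_a$ outside a compact subset of $(0,\infty)$.

\begin{prop}\label{mono}
If $T=T_n\to\infty$ sufficiently slowly, then for every increasing test
function $f$,
\[
\limsup_{n\to\infty}\left(\E\langle f\rangle_{M_{\theta+T}}
-\E\langle f\rangle_{M_\theta}\right)\le0.
\]
\end{prop}

\begin{proof}
Let $\bar p_t(\la)=\int p_t(O\diag(\la)O^*)\,dO$, write
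$\partial_a=\partial/\partial\la_a$, and put
\[
\ell_i(t)=-\frac1{n^2}\,
\frac{(\partial_{i+1}-\partial_i)\log\bar p_t(\la)}{\la_{i+1}-\la_i},
\]
evaluated at the eigenvalues of $M_t$. To second order in $\alpha$, adding
$\alpha B_i$ moves $\la_{i+1}$ up and $\la_i$ down by
$\alpha^2/(2(\la_{i+1}-\la_i))$. Therefore
\[
\frac{(\partial_{i+1}-\partial_i)\bar p_t(\la)}{\la_{i+1}-\la_i}
=\int(\partial_{B_i}^2p_t)(O\diag(\la)O^*)\,dO.
\]
Given $\la$, the law of $O$ is proportional to $p_t(O\diag(\la)O^*)dO$. So
\eqref{trivial} gives $\ell_i(t)\le1/t$, and Lemma \ref{hess} gives
$\ell_i(t)\le\E[L(B_i)\,|\,\la]$. We let $l\to\infty$ in Lemma \ref{loss}
and find that $\frac1n\sum_i\E\,\ell_i(t)_+\to0$ for every $t>0$. By
dominated convergence,
\begin{equation}\label{intloss}
\int_\theta^{\theta+T}\frac1n\sum_i\E\,\ell_i(t)_+\,dt\to0
\end{equation}
for every fixed $T$, hence also if $T\to\infty$ slowly.

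The function $\Phi(M)=\langle f\rangle_M$ is bounded, Lipschitz and
unitarily invariant, and $p_t$ solves the heat equation with diffusion
constant $1/(2n^2)$. Integration by parts gives
\[
\frac d{dt}\E\,\Phi(M_t)
=-\frac1{2n^2}\,\E\sum_a\partial_a\Phi\;\partial_a\log\bar p_t
=\frac12\,\E\sum_ig_i\frac{\partial\Phi}{\partial g_i}\,\ell_i(t).
\]
Since $0\le g_i\,\partial\Phi/\partial g_i\le C/n$, the claim follows from
\eqref{intloss}.
\end{proof}

\section{Model problem}\label{sec:model}

The model problem is the Gaussian ensemble with a regular source and a
variance that is barely above the microscopic scale.

\begin{prop}\label{relax}
Let $A$ be regular with $\mu(A)\to\mu$, and let $N$ be an independent GUE
matrix. If $T\to\infty$ sufficiently slowly, then
\[
\mu\big(A+\sqrt{T/n}\,N\big)\to\int\Sine_{1/\bar g}\,d\mu .
\]
\end{prop}

We use the saddle point method as in \cite{Jo,Sh,CNV}. We give the details,
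because $T$ may grow arbitrarily slowly. Let $a_1<\dots<a_n$ be the
eigenvalues of $nA$. Given $A$, the eigenvalues $a_i'$ of
$n(A+\sqrt{T/n}\,N)$ are determinantal with kernel \cite{BH,Jo}
\begin{equation}\label{BHkernel}
\frac1{(2\pi i)^2T}\int dw\oint dz\;
\frac{e^{((w-y)^2-(z-x)^2)/(2T)}}{w-z}\prod_j\frac{w-a_j}{z-a_j}.
\end{equation}
Here $z$ encircles all the $a_j$ counterclockwise, and $w$ runs up a
vertical line to the right of that contour. Put
\[
\Psi(z)=z+\sum_j\frac T{z-a_j},\qquad
v(u)=\inf\Big\{v>0:\sum_j\frac T{(u-a_j)^2+v^2}\le1\Big\}.
\]
By Biane \cite{Bi}, $x(u)=\Psi(u+iv(u))$ is an increasing homeomorphism of
$\R$. Where $v(u)>0$, differentiation gives
$x'(u)\Re\big(1/\Psi'(u+iv(u))\big)=1$. Finally let
$\nu_u=\frac1T\sum_j\delta_{(a_j-u)/T}$.

\begin{lem}\label{saddle}
Consider a sequence of deterministic data with $T\to\infty$. Suppose that
$\nu_u\to\rho\,d\alpha$ vaguely, with $0<\rho<\infty$, and that
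$\nu_u([-r,r])\le Cr$ for all $r\ge1$. Then $x'(u)\to1$, and the points
$a_i'-x(u)$ converge in law to the process with kernel \eqref{sine}.
\end{lem}

\begin{proof}
Put $b=v(u)/T$ and
\[
\phi(z)=\frac{z^2}2+\frac{u-x(u)}T\,z+\int\log(z-\alpha)\,\nu_u(d\alpha).
\]
By the hypotheses, $\int(\alpha^2+y^2)^{-1}\nu_u(d\alpha)\to\pi\rho/y$ for
$y>0$, and $\phi''(z)=\Psi'(u+Tz)\to1$ locally uniformly off the real axis.
So $b\to\pi\rho$, $\phi'(\pm ib)=0$, and $x'(u)\to1$.

In \eqref{BHkernel} put $x=x(u)+\xi$ and $y=x(u)+\eta$, and replace $z,w$ by
$u+Tz$, $u+Tw$. Move the $w$-contour to $i\R$ and the $z$-contour to
$\R\pm ib$. Up to a conjugation that does not affect determinants, the
kernel becomes
\begin{equation}\label{split}
\frac{\sin b(\xi-\eta)}{\pi(\xi-\eta)}+\frac1{(2\pi i)^2}\iint
\frac{e^{T(\phi(w)-\phi(z))+z\xi-w\eta}}{w-z}\,dw\,dz,
\end{equation}
where the first term comes from the residue at $w=z$.

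On the imaginary axis,
$\frac d{dy}\Re\phi(iy)=y\big(\int(\alpha^2+y^2)^{-1}\nu_u(d\alpha)-1\big)$.
This is positive for $0<y<b$, negative for $y>b$, and eventually at most
$-y/3$ for all $y\ge2b$. So
$\Re(\phi(iy)-\phi(ib))\le\min(0,C-y^2/6)$. On the horizontal line,
\[
\phi(ib+r)-\phi(ib)=\frac{r^2}2+\int\left[\log\Big(1+\frac r{ib-\alpha}\Big)
-\frac r{ib-\alpha}\right]\nu_u(d\alpha).
\]
Split the integral at $|\alpha|=2|r|$ and use the bound on $\nu_u$. For
$|r|\ge2$ its real part is at least $-C|r|\log|r|$. For bounded $r$ we use
$\phi''\to1$. Thus eventually $\Re(\phi(ib+r)-\phi(ib))\ge r^2/4$ for all
real $r$, and the lower line is symmetric. For bounded $\xi,\eta$ the double
integral in \eqref{split} is therefore at most
\[
C\iint\frac{e^{-Tr^2/4+C|r|}\min(1,e^{C-y^2/6})}{\sqrt{r^2+(|y|-b)^2}}\,dr\,dy,
\]
which tends to zero by dominated convergence. So the kernel converges
locally uniformly to \eqref{sine}.
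\end{proof}

\begin{proof}[Proof of Proposition \ref{relax}]
Let $f\ge0$ be continuous with compact support in $(0,\infty)^m$, and let
$\psi$ be a continuous probability density with compact support. Denote the
gaps of the $a_i'$ by $g_i'$, and put
\[
\mathcal I(u)=\E\Big[\sum_if(g_i',\dots,g_{i+m-1}')\,\psi(a_i'-x(u))
\,\Big|\,A\Big].
\]
Let $u$ be uniform on $[a_\iota,a_{\iota+1}]$. Since $x(\cdot)$ is
increasing, a change of variables gives
\begin{equation}\label{fatou}
\E\langle f\rangle_{A+\sqrt{T/n}\,N}\ge
\frac{n-1}n\,\E\left[g_\iota\,x'(u)\,\mathcal I(u)\right].
\end{equation}
By $\mu(A)\to\mu$ and the ergodic theorem, if $T\to\infty$ slowly enough,
then $(g_\iota,\nu_u)$ converges in law to $(g_0,d\alpha/\bar g)$ under
$\mu$. By Lemma \ref{reg}(b), $\sup_{r\ge1}\nu_u([-r,r])/r$ is tight. The
quantity $x'(u)\mathcal I(u)$ depends only on $\nu_u$ and $T$. Along
subsequences we can therefore use Skorokhod's representation, Lemma
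\ref{saddle} and Fatou's lemma. They show that the lower limit of
\eqref{fatou} is at least
\[
\int\frac{g_0}{\bar g}\,\Sine_{1/\bar g}(f)\,d\mu
=\int\Sine_{1/\bar g}(f)\,d\mu .
\]
The equality holds because $\bar g$ is the conditional expectation of $g_0$
given the shift invariant events. Since $\int\Sine_{1/\bar g}\,d\mu$ is a
probability measure, these lower bounds for all $f\ge0$ imply convergence.
\end{proof}

\section{Undoing the transformations}\label{sec:undo}

The perturbation in \eqref{defHt} is much larger than $1/n$ in operator
norm. Still it does not affect the gaps when $\theta$ is small.

\begin{prop}\label{stable}
Let $\theta=\theta_n\to0$, $\f\le1$ and $K\f^2\le\theta$, and let $H_\theta$
be given by \eqref{defHt} with $t=\theta$. Then
$\E|\langle f\rangle_{H_\theta}-\langle f\rangle_H|\to0$ for every bounded
uniformly continuous $f$.
\end{prop}

\begin{proof}
Let $\mathbf N_\tau$ and $\mathbf W_\tau$ be independent Hermitian Brownian
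motions whose entries have variance $\tau$, and let
$\alpha=(K\f^2/\theta)^{1/2}\le1$. Put
\[
\mathbf H_\tau=nH+\mathbf N_\tau
-\alpha\left(Z^*\mathbf W_\tau+\mathbf W_\tau Z+\f Z^*\mathbf W_\tau Z\right).
\]
Then $(H,\mathbf H_\theta)$ has the law of $(H,nH_\theta)$. Write
$a_j=n\la_j$ for the eigenvalues of $nH$. Fix $\zeta$ with
$\eta=\Im\zeta>0$, and put
\[
G_\tau=(\mathbf H_\tau-a_\iota-\zeta)^{-1},\qquad
\mathfrak m_\tau=\max\left\{|\Tr QG_\tau|:Q=1,Z,Z^*,Z^*Z\right\}.
\]

We first show that $\mathfrak m_0$ is tight. Let $F(z)=\sum_j(a_j-z)^{-1}$.
By the weak type inequality for the Hilbert transform, the set of real $x$
with $|F(x+i)|>b$ has length at most $Cn/b$. For the labels $\iota$ with
$\Gamma\le b_0$, the intervals $[a_\iota,a_\iota+1/b_0)$ are disjoint, and on
them $|F(x+i)-F(a_\iota+\zeta)|\le C(b_0,\zeta)$. So
$\Tr G_0=F(a_\iota+\zeta)$ is tight by Lemma \ref{reg}(b). For the other
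three matrices $Q$, the diagonal entries in the eigenbasis of $H$ are
independent, with common mean $0$ or $2$ and variance $O(1/n)$. As
$|G_0|^2=\Im\Tr G_0/\eta$, the traces $\Tr QG_0$ are tight too.

We may assume $\|Z\|\le3$. The rule
$d\mathbf W\,B\,d\mathbf W=(\Tr B)\,d\tau$ shows that
$d\mathbf H\,G\,d\mathbf H=\Sigma\,d\tau$ with $\|\Sigma\|\le C\mathfrak m$.
By It\^o's formula,
\[
d\Tr QG=-\Tr(GQG\,d\mathbf H)+\Tr(QG\Sigma G)\,d\tau .
\]
Since $|G|^2\le\mathfrak m/\eta$ and $\|G\|\le1/\eta$, the drift is at most
$C\mathfrak m^2/\eta$, and the quadratic variation grows at a rate at most
$C\mathfrak m/\eta^3$. We stop the process when $\mathfrak m$ reaches
$\mathfrak m_0+1$. As $\theta\to0$, Doob's inequality gives
$\Tr G_\theta-\Tr G_0\to0$ in probability.

This holds for every $\zeta$. As functions of $\zeta$ the two traces map the
upper half-plane to itself, so they form tight families of analytic
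functions, and along subsequences they converge jointly in law to the same
limit. By Stieltjes inversion the spectra of $\mathbf H_\theta$ and $nH$,
seen from $a_\iota$, converge jointly to the same configuration. By Lemma
\ref{reg}(a) it has simple points, infinitely many on each side. So for
fixed $m$ and $\ep>0$, with probability tending to one, some $m+1$
consecutive eigenvalues of $\mathbf H_\theta$ are within $\ep$ of
$a_\iota,\dots,a_{\iota+m}$, respectively. This matching is injective on the
labels with $g_i>2\ep$. We let $\ep\to0$ and use the regularity of $H$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{main1}}
Tightness follows from Proposition \ref{wegner} and Lemma \ref{reg}(a). Let
$\mathcal S$ be the set of measures \eqref{mixture}. It is closed under weak
convergence, since tightness of the laws of $\log g_0$ implies tightness of
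the mixing measures.

Fix $\theta$, and take a subsequence along which $\mu(M_\theta)\to\mu$. The
matrix $M_{\theta+T}$ has the law of $M_\theta+\sqrt{T/n}\,N'$ with an
independent GUE matrix $N'$. Let $T\to\infty$ so slowly that both
Proposition \ref{mono} and Proposition \ref{relax} apply. They show that
\[
\mu^*=\int\Sine_{1/\bar g}\,d\mu
\]
satisfies $\mu^*(f)\le\mu(f)$ for all increasing test functions. By
approximation this holds for all bounded continuous increasing functions of
finitely many gaps. By Strassen's theorem, see \cite{KKO}, there is a
coupling of $g^*\sim\mu^*$ and $g\sim\mu$ with $g_j^*\le g_j$ for all $j$.

The mean gaps then satisfy $\bar g^*\le\bar g$. They have the same law by
the definition of $\mu^*$, and they are finite. So they are equal, and
\[
\frac1k\sum_{j=1}^k|g_j-g_j^*|\to0\qquad\text{almost surely.}
\]
For a bounded Lipschitz function $f$ of finitely many gaps, the averages of
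$f$ over the first $k$ shifts of $g$ and of $g^*$ therefore differ by $o(1)$.
Taking expectations, we get $\mu(f)=\mu^*(f)$. Thus $\mu=\mu^*\in\mathcal S$.

We have shown, for every fixed $\theta$, that the distance from
$\mu(H_\theta)$ to $\mathcal S$ tends to zero in a metric for weak
convergence. The same then holds if $\theta=\theta_n\to0$ slowly enough. By
Proposition \ref{stable} every limit point of $\mu(H)$ is a limit point of
$\mu(H_{\theta_n})$, so it belongs to $\mathcal S$. \hfill\qedsymbol

\subsection{Proof of Theorem \ref{main2}}
Let $f_k$ be the average of $f-\Sine_1(f)$ over $k$ consecutive shifts of the
gap sequence. Then
\[
\E\left|\langle f\rangle_H-\Sine_1(f)\right|
\le\int|f_k|\,d\mu(H)+O\Big(\frac{k+m}n\Big).
\]
The function $|f_k|$ is scale invariant, so it has the same integral under
all measures \eqref{mixture}. By Theorem \ref{main1} the right-hand side
tends to $\Sine_1(|f_k|)$. This tends to zero as $k\to\infty$ by ergodicity,
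which proves \eqref{lln}. The spacing \eqref{unfold} is the scale invariant
function $kg_i/(g_i+\dots+g_{i+k-1})$, and under $\Sine_1$ it tends to $g_i$
almost surely as $k\to\infty$. This gives the second statement.
\hfill\qedsymbol

\subsection{Proof of Theorem \ref{main3}}
Suppose that the set of sources in the theorem has measure at least
$e^{-Cn^2}$ along a subsequence. Let $Y$ be a GUE matrix conditioned to lie
in this set, independent of $X$. Then $D(Y\|\gamma_n)\le Cn^2$ and
$\E|\langle f\rangle_{X+Y}-\Sine_1(f)|>\ep$. This contradicts Theorem
\ref{main2}. \hfill\qedsymbol

\section{Sharpness of the assumptions}\label{sec:ex}

\subsection*{(1) Two independent summands are needed}
Let $X$ have Haar distributed eigenvectors and eigenvalues
$j/n+\upsilon_j/n^2$, with independent $\upsilon_j$ uniform on $[0,1]$. Then
$\Delta(\la)^2\ge e^{-Cd}$. By \eqref{weyl} the density of $X$ is at most
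$(Cn)^{d/2}$, so $X$ is admissible. All its gaps tend to $1$. If $G$ is an
independent GUE matrix, then $X-G$ and $G$ are admissible and their sum is
$X$. The example also shows that the exceptional set in Theorem \ref{main3}
may contain $A=0$.

\subsection*{(2) The order of the entropy and the average over labels}
For $k\le n/2$ let $A=\diag(j/n^3)_{j\le k}$, and put
\[
X=(G_1\oplus A)+n^{-5}G_3,\qquad Y=(G_2\oplus0)+n^{-5}G_4,
\]
with independent GUE matrices $G_1,G_2$ of size $n-k$ and $G_3,G_4$ of size
$n$. Both laws are Gaussian, with relative entropy $O(n^2+kn\log n)$. With
probability tending to one, $G_1+G_2$ has no eigenvalue in
$[-2n^{-2},2n^{-2}]$, and the number of its negative eigenvalues is within
$n^{2/3}$ of $(n-k)/2$. Then $X+Y$ has $k$ consecutive eigenvalues in the
middle of its spectrum whose spacings are all $n^{-3}(1+o(1))$.

For $k=\lfloor\ep n\rfloor$ the relative entropies are at most
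$C\ep n^2\log n$ for large $n$, and the conclusions of Theorems \ref{main1}
and \ref{main2} fail. For $k=\lfloor n/\log n\rfloor$ both matrices are
admissible, and universality fails at every label within $k/4$ of $n/2$.

\end{document}
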